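\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\nm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
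\newcommand{\eps}{\varepsilon}

\title{Global regularity for two-dimensional perfect fluids\\ with vorticity under an elastic beam}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional incompressible Euler equations, coupled through their free surface to an undamped Euler--Bernoulli beam. In infinite depth, we prove that all smooth periodic data with finite energy and compactly supported vorticity, of any size, give rise to a global smooth solution. In finite depth, contact with the bottom is the only possible singularity. Global regularity was previously known for irrotational flows. The proof combines the $L^4$ Strichartz inequality on the circle with a tame estimate whose constant involves only conserved quantities and the distance to the bottom.
\end{abstract}

\section{Introduction}

In this paper, we prove global regularity for a perfect fluid with vorticity whose free surface is covered by an elastic beam. Neither the fluid nor the beam dissipates energy, and the data are not assumed to be small.

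The motion is two-dimensional and periodic in the horizontal variable $x\in\T=\R/2\pi\mathbf Z$. The depth at rest is $h\in(0,+\infty]$, and at time $t$ the fluid fills
\[
\Omega(t)=\{(x,y)\in\T\times\R;\ -h<y<\eta(t,x)\}.
\]
We denote by $\Sigma(t)$ the graph of $\eta(t,\cdot)$ and by $\Gamma$ the bottom $\{y=-h\}$. Conditions on $\Gamma$ are void when $h=\infty$. We write $N=(-\eta_x,1)$, and $\ul F(x)=F(x,\eta(x))$ for the trace on $\Sigma$ of a function $F$.

The velocity $v$ and the pressure $p$ solve the Euler equations with gravity $g\geq0$,
\begin{equation}\label{eq:Euler}
\partial_tv+v\cdot\nabla v+\nabla p=-ge_y,\qquad \dive v=0\quad\text{in }\Omega(t),\qquad v_2=0\quad\text{on }\Gamma.
\end{equation}
The beam, whose tension is $\sigma\geq0$, follows the fluid and is driven by its pressure:
\begin{equation}\label{eq:beam}
\partial_t\eta=N\cdot\ul v,\qquad \partial_t^2\eta+\partial_x^4\eta-\sigma\partial_x^2\eta=\ul p .
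\end{equation}
The mean of $\eta$ is conserved and we take it to be zero.

We call $(\eta_0,v_0)$ \emph{admissible} if $\eta_0\in C^\infty(\T)$ has zero mean, $\eta_0>-h$, and $v_0\in H^\infty(\Omega(0))$ is divergence free, is tangent to $\Gamma$, and has a vorticity $\omega_0=\curl v_0$ with bounded support. The vorticity need not vanish near the beam, and the condition on its support is empty when $h<\infty$. A \emph{smooth solution} is one for which $\eta$ and $v$ are $C^\infty$, $\eta>-h$, and all derivatives of $v$ are bounded in $L^2(\Omega(t))$ on compact time intervals. Such a solution conserves the energy
\begin{equation}\label{eq:energy}
E=\frac12\int_{\Omega(t)}|v|^2\dd x\dd y+\frac12\int_\T\big(\eta_t^2+\eta_{xx}^2+\sigma\eta_x^2+g\eta^2\big)\dd x,
\end{equation}
as well as the $L^p$ norms of $\omega=\curl v$, which is transported by $v$.

\begin{rem}
\begin{itemize}
\item The initial velocity of the beam is $N\cdot\ul{v_0}$. The additive constant in the pressure is fixed by \eqref{eq:beam}.
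\item No sign condition of Rayleigh--Taylor type is needed.
\item By the Cauchy--Schwarz inequality on Fourier coefficients,
\begin{equation}\label{eq:sup}
\nm{\eta}_{L^\infty}^2\leq\frac{\pi^3}{90}\nm{\eta_{xx}}_{L^2}^2\leq\frac{\pi^3}{45}E .
\end{equation}
\end{itemize}
\end{rem}

In a fixed domain, smooth solutions of the two-dimensional Euler equations are global, by the work of Wolibner~\cite{Wolibner}, Yudovich~\cite{Yudovich} and Kato~\cite{Kato}. For water waves this fails, since the surface can self-intersect~\cite{CCFGG}. Blow-up conditions were obtained by de Poyferr\'e~\cite{dP} for irrotational flows, and by Wang, Zhang, Zhao and Zheng~\cite{WZZZ} and Ifrim, Pineau, Tataru and Taylor~\cite{IPTT} with vorticity. They involve norms that the energy does not control. Long-time results for water waves with vorticity, such as~\cite{IT,GP}, concern small data.

For a beam on top of a \emph{viscous} fluid, Grandmont and Hillairet~\cite{GH} constructed global strong solutions when the beam is damped. Schwarzacher and Su~\cite{SS} treated the undamped beam up to contact. The inviscid system with vorticity was studied in three dimensions by Kukavica and Tuffaha~\cite{KT}, who proved local existence and uniqueness. For irrotational flows, Alazard, Kukavica and Tuffaha~\cite{AKT} constructed global weak solutions.

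The work closest to ours is that of Alazard, Shao and Yang~\cite{ASY}. They proved that the two-dimensional \emph{irrotational} problem is globally well posed in the energy space and propagates regularity. To our knowledge, the question of global regularity for flows with vorticity has remained open. Our first result settles it for periodic flows in infinite depth.

\begin{thm}\label{thm:infinite}
Let $h=\infty$. For all admissible data $(\eta_0,v_0)$, the system \eqref{eq:Euler}--\eqref{eq:beam} has a unique smooth solution, defined for all $t\in\R$.
\end{thm}

In finite depth we obtain a blow-up condition in which only the distance to the bottom appears.

\begin{thm}\label{thm:finite}
Let $h<\infty$, let $(\eta_0,v_0)$ be admissible, and let $[0,T)$ be the maximal interval of existence of the unique smooth solution. Then either $T=+\infty$, or
\[
\lim_{t\to T}\ \min_{x\in\T}\big(h+\eta(t,x)\big)=0 .
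\]
In particular, the solution is global as soon as $E<45h^2/\pi^3$.
\end{thm}

The last condition restricts neither the size of the vorticity nor any higher norm of the data. We do not decide whether contact can occur at higher energies. Both theorems rest on the following bound, in which no derivative of the vorticity appears.

\begin{thm}\label{thm:bound}
Let $0<h\leq\infty$. Consider a smooth solution on $[0,T)$ with admissible data, such that $h+\eta\geq d_0>0$. There is a constant $\mathcal K$, depending only on $h,g,\sigma,d_0,E$ and $\nm{\omega_0}_{L^2\cap L^\infty}$, such that for $0\leq t<T$,
\[
\nm{\eta(t)}_{H^3}+\nm{\eta_t(t)}_{H^1}\leq\mathcal Ke^{\mathcal Kt}\big(1+\nm{\eta(0)}_{H^3}+\nm{\eta_t(0)}_{H^1}\big).
\]
\end{thm}

We use the strategy of~\cite{dP}, itself based on~\cite{ABZ}. One reduces the problem to the surface and proves \emph{tame} estimates, which are linear in the highest norm and whose constants depend only on weak norms. Here the weak norms can be lowered all the way to the conserved quantities, so the blow-up condition becomes a global result.

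The idea of writing the surface equations as a semilinear Schr\"odinger equation, and of applying Strichartz estimates to it, is due to~\cite{ASY}. The splitting of the velocity that we use is that of Castro and Lannes~\cite{CL}. We arrive at an equation $\partial_tu+i\Lambda u=\NN$, where $u$ is at the level of $(\eta_{xx},\eta_t)$ and $\NN$ depends on $u$ and $\omega$. The two new estimates are
\[
\nm{\NN}_{W^{1,4/3}}\leq K_0\big(1+\nm{u}_{W^{1,4}}\big),\qquad
\nm{\NN}_{H^{7/4}}\leq K_1\big(1+\nm{u}_{H^{7/4}}\big).
\]
The constant $K_0$ is controlled by the conserved quantities and the depth, and $K_1$ depends in addition on $\nm{u}_{H^1}$. The first estimate matches the $L^4$ inequality of Zygmund~\cite{Zygmund} and Bourgain~\cite{Bourgain}, and gives Theorem~\ref{thm:bound}. The second holds because the pressure created by a bounded vorticity is almost two derivatives smoother than this vorticity. It makes the potential part of the velocity Lipschitz before any derivative of $\omega$ has been estimated. From there the classical argument for a fixed domain applies.

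Section~\ref{sec:ell} contains the elliptic estimates, including the tame estimates of the Dirichlet--Neumann operator. The system is reduced in Section~\ref{sec:red}, and the source term is estimated in Section~\ref{sec:source}. The a priori estimates are derived in Section~\ref{sec:energy}. In Section~\ref{sec:proof} we construct local solutions and prove the theorems. Appendix~\ref{ap} collects two tools from harmonic analysis.

\section{Elliptic regularity}\label{sec:ell}

Time is fixed in this section, and $\eta>-h$ is smooth with zero mean. We put
\[
d=\min\big(1,\min_\T(h+\eta)\big),\qquad \zeta(x)=x+i\eta(x).
\]
We denote by $C_0$ any constant bounded by a nondecreasing function of $\nm{\eta}_{H^2}$ and $1/d$, and by $C_1$ the same with $\nm{\eta}_{H^3}$ in place of $\nm\eta_{H^2}$. All constants may depend on $h,g,\sigma$ and on the indices of the spaces involved. We write $D=-i\partial_x$. The Hilbert transform, of symbol $-i\operatorname{sgn}k$, is $\HH$, and $P$ is the projector on the frequencies $k>0$.

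\subsection{Harmonic extension}

For a smooth real function $\psi$ on $\T$, let $\phi$ be the harmonic function such that $\ul\phi=\psi$, $\partial_y\phi=0$ on $\Gamma$ and $\nabla\phi\in L^2(\Omega)$. The Dirichlet--Neumann operator $G(\eta)\psi=N\cdot\ul{\nabla\phi}$ is symmetric and nonnegative. We set
\[
R(\eta)=G(\eta)-|D|,
\]
and we write $G$ and $R$ when there is no ambiguity.

\begin{defn}
Let $\mathcal A$ be the real vector space of periodic holomorphic functions of $x+iy\in\Omega$ that are smooth up to the boundary, and that are real on $\Gamma$ if $h<\infty$, or tend to a real constant as $y\to-\infty$ if $h=\infty$.
\end{defn}

This space is stable under differentiation, and $\phi$ is the real part of a unique $\Phi\in\mathcal A$. The Cauchy--Riemann equations give
\begin{equation}\label{eq:f}
f:=\partial_x\ul\Phi=\zeta_x\,\ul{\Phi'}=\psi_x-iG\psi .
\end{equation}
Hence $Pf=-iPR\psi$. Since $R\psi$ is real with zero mean,
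\begin{equation}\label{eq:RP}
R\psi=2\RE(iPf).
\end{equation}

\begin{lem}\label{lem:Rellich}
We have $C_0^{-1}\nm{\psi_x}_{L^2}\leq\nm{G\psi}_{L^2}\leq C_0\nm{\psi_x}_{L^2}$. For $0\leq\tau\leq1$, we have $\nm{\ul\Phi}_{H^\tau}\leq C_0\nm{\psi}_{H^\tau}$.
\end{lem}
\begin{proof}
Cauchy's theorem for $(\Phi')^2$ gives the Rellich identity
\[
\int_\T\frac{\psi_x^2-(G\psi)^2-2\eta_x\psi_xG\psi}{1+\eta_x^2}\dd x=\int_\Gamma\phi_x^2\dd x .
\]
The right-hand side is nonnegative. By reflection across $\Gamma$ and the mean value property, it is at most $C_0\nm{\nabla\phi}_{L^2}^2\leq C_0\nm{G\psi}_{L^2}\nm{\psi_x}_{L^2}$. The first statement follows from Young's inequality.

By symmetry, $G$ also maps $L^2$ to $H^{-1}$ with norm at most $C_0$. Now $\partial_x\IM\ul\Phi=-G\psi$, and Cauchy's theorem for $\Phi$ gives $\int\IM\ul\Phi\dd x=-\int\eta_x\psi\dd x$. This proves the second statement for $\tau=0,1$, and we interpolate.
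\end{proof}

\subsection{Estimates in the fluid domain}

\begin{lem}\label{lem:ell}
Let $\nabla\varphi\in H^\infty(\Omega)$, and suppose that on $\Gamma$ either $\varphi$ is constant or $\partial_y\varphi=0$. Then
\begin{align}
\nm{\nabla\varphi}_{W^{1,p}}&\leq C_0\big(\nm{\Delta\varphi}_{L^p}+\Vert\ul\varphi\Vert_{H^2}+\nm{\nabla\varphi}_{L^2}\big),\qquad p=2,4,\label{eq:W24}\\
\nm{\nabla\varphi}_{C^{1,1/4}}&\leq C_1\big(\nm{\Delta\varphi}_{C^{1/4}}+\Vert\ul\varphi\Vert_{C^{2,1/4}}+\nm{\nabla\varphi}_{L^2}\big).\label{eq:Schauder}
\end{align}
If moreover $\ul\varphi=0$, then
\begin{align}
\nm{\nabla\varphi}_{W^{1,p}}&\leq C_1\big(\nm{\Delta\varphi}_{L^p}+\nm{\nabla\varphi}_{L^2}\big),\qquad 2\leq p<\infty,\label{eq:W2p}\\
\nm{\nabla^2\varphi}_{L^\infty}&\leq C_1\big(\nm{\nabla\varphi}_{L^2}+(1+\nm{\Delta\varphi}_{L^\infty})\log(2+\nm{\nabla\Delta\varphi}_{L^\infty})\big).\label{eq:log}
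\end{align}
\end{lem}
\begin{proof}
These are local estimates. Away from $\Sigma$ they are the usual interior or flat boundary estimates. When $h=\infty$, these are summed over slabs of unit height using $\ell^2\subset\ell^p$. Near $\Sigma$, the constant $C_1$ controls the $C^{2,1/2}$ norm of $\eta$, so \eqref{eq:Schauder} and \eqref{eq:W2p} are the Schauder and Calder\'on--Zygmund estimates \cite[Chapters 6 and 9]{GT}.

Estimate \eqref{eq:log} is classical as well. We recall why its constant is of the form $C_1$. In a bounded slab, it suffices by Schauder's estimates to treat zero Dirichlet data. Extend $\Delta\varphi$ and split it into Littlewood--Paley blocks $g_j$, with corresponding solutions $\varphi_j$. The Schauder estimates in non-divergence and in divergence form give
\[
\nm{\nabla\varphi_j}_{C^{1,1/4}}\leq C_12^{j/4}\nm{g_j}_{L^\infty},\qquad \nm{\nabla\varphi_j}_{C^{1/4}}\leq C_12^{-3j/4}\nm{g_j}_{L^\infty}.
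\]
By interpolation, $\nm{\nabla^2\varphi_j}_{L^\infty}\leq C_1\nm{g_j}_{L^\infty}\leq C_1\min(\nm{\Delta\varphi}_{L^\infty},2^{-j}\nm{\Delta\varphi}_{W^{1,\infty}})$, and we sum over $j$.

For \eqref{eq:W24} we use a regularizing change of variables, as in~\cite{ABZ,dP}. Let $\rho(x,z)=z+e^{\eps z|D|}\eta(x)$ for $-d/2<z<0$. With $\eps=1/C_0$ we have $1/2\leq\partial_z\rho\leq3/2$, and $\rho$ is bounded by $C_0$ in $H^{5/2}\subset W^{2,4}\cap C^{1,1/2}$. The function $\varphi^\sharp=\varphi(x,\rho(x,z))$ solves a uniformly elliptic equation in non-divergence form with $C^{1/2}$ coefficients. Its right-hand side is $(\Delta\varphi)^\sharp+c\,\partial_z\varphi^\sharp$, where $\nm c_{L^4}\leq C_0$, and its boundary value has a lifting in $H^{5/2}$. After a cutoff in $z$ we apply \cite[Theorem 9.13]{GT}. We have
\[
\Vert c\,\partial_z\varphi^\sharp\Vert_{L^p}\leq C_0\Vert\nabla\varphi^\sharp\Vert_{L^r},\qquad (p,r)=(2,4)\text{ or }(4,\infty).
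\]
Since $W^{1,p}\subset L^r$ is compact, this term is absorbed, up to $C_0\nm{\nabla\varphi}_{L^2}$. The same product bound allows us to return to the original variables.
\end{proof}

\subsection{Straightening the boundary}

For high norms a simpler change of variables is enough. Let $S=\T\times(-h,0)$ and
\[
\wt F(x,z)=F\big(x,z+\kappa(z)\eta(x)\big),\qquad(x,z)\in S.
\]
If $h<\infty$ we take $\kappa(z)=1+z/h$. If $h=\infty$ we take $\kappa(z)=e^{z/L}$ with $L=2+2\sqrt E$, and we only consider surfaces with $\nm\eta_{L^\infty}\leq L/2$. By \eqref{eq:sup}, solutions of energy $E$ satisfy this with a margin of~$1$. In both cases $1+\kappa'\eta\geq1/C_0$. Constants in estimates on $S$ may depend on $L$.

\begin{lem}\label{lem:divcurl}
Let $k\geq1$ be an integer, and let $A\in H^\infty(\Omega)$ be a vector field tangent to $\Gamma$. Then
\[
\Vert\wt A\Vert_{H^k}\leq C_1\Big(\Vert\wt{\dive A}\Vert_{H^{k-1}}+\Vert\wt{\curl A}\Vert_{H^{k-1}}+\nm{N\cdot\ul A}_{H^{k-1/2}}+\nm A_{L^2}+\nm\eta_{H^{k+1}}\nm A_{L^\infty}\Big).
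\]
\end{lem}
\begin{proof}
For $k=1$ this is the classical div--curl inequality in a $C^2$ domain. Let $k\geq2$ and $|\alpha|=k-1$. The coefficients of the straightened divergence and curl are smooth functions of $\kappa\eta_x$ and $\kappa'\eta$. By Moser's inequalities, the commutators of $\partial^\alpha$ with these two operators, applied to $\wt A$, are bounded in $L^2$ by
\[
C_1\big(\Vert\wt A\Vert_{H^{k-1}}+\nm\eta_{H^{k+1}}\nm A_{L^\infty}\big).
\]
The same bound holds for $[\partial_x^{k-1},\kappa\eta_x]\wt A$ in $H^1(S)$, hence for its trace in $H^{1/2}$. The case $k=1$ then estimates $\partial_x^{k-1}\wt A$ in $H^1$.

The straightened divergence and curl of $\partial^\alpha\wt A$ determine $\partial_z\partial^\alpha\wt A$ in terms of $\partial_x\partial^\alpha\wt A$. This gives the other derivatives, by induction on the number of vertical ones. Finally, $\Vert\wt A\Vert_{H^{k-1}}$ is absorbed by interpolation.
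\end{proof}

\subsection{The Dirichlet--Neumann operator}

When the surface is flat and the depth infinite, $P$ annihilates the traces of elements of $\mathcal A$. In general it gains a derivative on them.

\begin{lem}\label{lem:Cauchy}
For $F\in\mathcal A$, $a\in C^\infty(\T;\mathbf C)$ and $0\leq\tau\leq1$,
\begin{align}
\nm{\partial_xP(a\ul F)}_{L^{4/3}}&\leq C_0\nm a_{H^1}\nm{\ul F}_{L^4},\label{eq:Ca}\\
\nm{\partial_xP(a\ul F)}_{H^\tau}&\leq C_1\nm a_{H^2}\nm{\ul F}_{H^\tau}.\label{eq:Cb}
\end{align}
\end{lem}
\begin{proof}
We call a remainder any function $r$ such that $\nm{r_x}_{L^\infty}\leq C_0\nm{\ul F}_{L^1}$. When $h<\infty$, we extend $F$ by reflection across $\Gamma$. The formulas of Cauchy and Plemelj give
\[
\ul F(x)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\T\frac12\cot\Big(\frac{\zeta(x)-\zeta(x')}2\Big)\zeta_x(x')\ul F(x')\dd x'+r(x).
\]
Here $r$ is a constant if $h=\infty$. If $h<\infty$ it is the integral over the reflected surface, which lies at distance at least $2d$ from $\Sigma$. In both cases it is a remainder.

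Fix an even function $\chi\in C_c^\infty(-\pi,\pi)$ equal to $1$ near $0$. The difference $\frac12\cot(Z/2)-\chi(\RE Z)/Z$ is smooth on the cylinder. Put $\delta(x,x')=(\eta(x)-\eta(x'))/(x-x')$, so that
\[
\frac{\zeta_x(x')}{\zeta(x)-\zeta(x')}-\frac1{x-x'}=\frac{-i\,\partial_{x'}\delta}{1+i\delta}.
\]
Subtracting the flat kernel, we get, up to a remainder,
\begin{equation}\label{eq:kernel}
(1+i\HH)\ul F(x)=-\frac1\pi\int\chi(x-x')\frac{\partial_{x'}\delta}{1+i\delta}\,\ul F(x')\dd x'.
\end{equation}

Let $M$ be the Hardy--Littlewood maximal function of $\eta_{xx}$. We have $\delta=\int_0^1\eta_x(x'+s(x-x'))\dd s$ and $(x-x')\partial_x\partial_{x'}\delta=\partial_x\delta-\partial_{x'}\delta$. Therefore
\begin{gather*}
|\partial_x\delta|+|\partial_{x'}\delta|\leq C\min\big(M(x),\nm{\eta_{xx}}_{L^2}|x-x'|^{-1/2}\big),\\
|\partial_x\partial_{x'}\delta|\leq CM(x)|x-x'|^{-1},\qquad|\delta-\eta_x(x)|\leq\nm{\eta_{xx}}_{L^2}|x-x'|^{1/2}.
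\end{gather*}
Since $|1+i\delta|\geq1$, it follows that
\[
\Big|\partial_x\Big(\chi\frac{\partial_{x'}\delta}{1+i\delta}\Big)-\frac{\partial_x\partial_{x'}(\chi\delta)}{\zeta_x(x)}\Big|\leq C_0\frac{1+M(x)}{|x-x'|^{1/2}} .
\]
Moreover, $\int\partial_{x'}(\chi\delta)\ul F\dd x'$ equals $-\pi[\eta,\HH]\partial_x\ul F$ up to a remainder. Differentiating \eqref{eq:kernel}, we obtain
\[
|\partial_xP\ul F|(x)\leq\big|\partial_x[\eta,\HH]\partial_x\ul F\big|(x)+C_0\big(1+M(x)\big)\int_{|x-x'|<\pi}\frac{|\ul F(x')|}{|x-x'|^{1/2}}\dd x'.
\]
We have $\nm M_{L^2}\leq C_0$ and $\nm M_{L^\infty}\leq C_1$. With Lemma~\ref{lem:comm}, this proves \eqref{eq:Ca}, and \eqref{eq:Cb} for $\tau=0$, in the case $a=1$. For general $a$, we write
\[
\partial_xP(a\ul F)=\partial_x[P,a]\ul F+a_xP\ul F+a\,\partial_xP\ul F
\]
and use Lemma~\ref{lem:comm} again.

To get \eqref{eq:Cb} for $\tau=1$, we write $\partial_x(a\ul F)=a_x\ul F+a\zeta_x\ul{F'}$. The first term is bounded in $H^1$ by $C\nm a_{H^2}\nm{\ul F}_{H^1}$, and the case $\tau=0$ applies to the second. By Lemma~\ref{lem:Rellich} we may view $\partial_xP(a\ul F)$ as a linear operator of $\RE\ul F$, and the general case follows by interpolation.
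\end{proof}

We can now prove the tame estimates of $R$. Recall that $f$ is defined by \eqref{eq:f}.

\begin{prop}\label{prop:R}
\begin{enumerate}
\item There is a constant $K$, depending only on $\nm\eta_{H^2}$, $1/d$ and $\nm f_{L^2}$, such that
\begin{equation}\label{eq:Rlow}
\nm{R\psi}_{W^{2,4/3}}+\nm{f^2/\zeta_x}_{W^{1,4/3}}\leq K\big(1+\nm{(\eta_{xx},f)}_{W^{1,4}}\big).
\end{equation}
\item For every real $s\geq1$,
\begin{equation}\label{eq:Rhigh}
\nm{R\psi}_{H^{s+1}}\leq C_1\big(\nm f_{H^s}+\nm\eta_{H^{s+2}}\nm f_{H^1}\big).
\end{equation}
\item For $0\leq\tau\leq1$,
\begin{equation}\label{eq:Rmid}
\nm{R\psi}_{H^{1+\tau}}\leq C_1\nm\psi_{H^{1+\tau}},\qquad\nm{\psi_x}_{H^\tau}\leq C_1\nm{G\psi}_{H^\tau}.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Since $\partial_x\ul F=\zeta_x\ul{F'}$, an induction shows that for $n\geq1$,
\begin{equation}\label{eq:chain}
\partial_x^nf=\zeta_x^{n+1}\,\ul{\Phi^{(n+1)}}+r_n .
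\end{equation}
Here $r_1=\zeta_{xx}f/\zeta_x$, and $r_n$ is a finite sum of terms
\[
c(\eta_x)\,\partial_x^{j_0}f\prod_{i=1}^l\partial_x^{j_i}\eta_{xx},\qquad l\geq1,\quad j_0+\dots+j_l=n-l,
\]
with $c$ smooth.

\emph{1.} Put $U=(\eta_{xx},f)$ and $Y=1+\nm U_{W^{1,4}}$. The Gagliardo--Nirenberg inequality gives $\nm U_{L^8}\leq KY^{3/10}$. Hence $\Vert\ul{\Phi''}\Vert_{L^4}\leq K(\nm{f_x}_{L^4}+\nm U_{L^8}^2)\leq KY$, and
\[
\nm{\partial_xr_1}_{L^{4/3}}+\nm{\partial_x(f^2/\zeta_x)}_{L^{4/3}}\leq K\nm U_{L^2}\big(\nm{U_x}_{L^4}+\nm U_{L^8}^2\big)\leq KY .
\]
We have $\partial_x^2Pf=\partial_xP(\zeta_x^2\ul{\Phi''})+P\partial_xr_1$. So \eqref{eq:Rlow} follows from \eqref{eq:Ca} and \eqref{eq:RP}.

\emph{2.} Write $s=n+\tau$ with $0\leq\tau<1$. The $H^{1+\tau}$ norm of a product is bounded by a sum of products of norms, in each of which one factor is taken in $H^{1+\tau}$ and the others in $H^1$. In a term of $r_n$, the factor $c(\eta_x)$ is bounded in $H^2$ by $C_1$. The other factors then give norms of $f$ and $\eta_{xx}$ in spaces $H^{1+e_i}$ with $\sum e_i\leq s-1$. Interpolating between $H^1$ and $H^s$, we find that $\nm{r_n}_{H^{1+\tau}}$ is bounded by the right-hand side of \eqref{eq:Rhigh}. By \eqref{eq:chain}, so is $\Vert\ul{\Phi^{(n+1)}}\Vert_{H^\tau}$. We apply $\partial_xP$ to \eqref{eq:chain} and conclude with \eqref{eq:Cb} and \eqref{eq:RP}.

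\emph{3.} Estimate \eqref{eq:Cb} with $a=1$, $F=\Phi$ and $\tau=1$ gives $\nm{R\psi}_{H^1}\leq C_1\nm\psi_{H^1}$. Thus $\nm f_{H^1}\leq C_1\nm\psi_{H^2}$, and \eqref{eq:Rhigh} shows that $R$ is bounded on $H^2$. The first inequality follows by interpolation. The second follows from $|D|\psi=G\psi-R\psi$, the bound on $H^1$, and Lemma~\ref{lem:Rellich}.
\end{proof}

\section{Reduction of the system}\label{sec:red}

Let $(\eta,v)$ be a smooth solution. Let $\psi$ be the function with zero mean such that $G(\eta)\psi=\partial_t\eta$, and let $\phi$ be its harmonic extension. Then
\[
v=\nabla\phi+w,
\]
where $w$ is divergence free, tangent to $\partial\Omega$, and orthogonal to $\nabla\phi$ in $L^2$. If $h<\infty$, the circulation $\gamma=\int_\Gamma v_1\dd x$ is conserved, because $\partial_tv_1+\partial_x(v_1^2/2+p)=0$ on $\Gamma$.

We have $w=(-\partial_y\Psi,\partial_x\Psi)$. The stream function $\Psi$ lies in the space of functions that have an $L^2$ gradient, vanish on $\Sigma$ and are constant on $\Gamma$. It is characterized by
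\begin{equation}\label{eq:Psi}
\int_\Omega\nabla\Psi\cdot\nabla\varphi=-\int_\Omega\omega\varphi+\gamma\,\varphi|_\Gamma
\end{equation}
for all $\varphi$ in this space, the last term being absent if $h=\infty$. In place of $\partial_t\eta$, we take as an unknown the total momentum $\theta=\partial_t\eta+\psi$.

\begin{defn}
The number $\gamma$ being fixed, a \emph{state} is a triple $(\eta,\theta,\omega)$ of smooth functions such that $\eta>-h$, $\eta$ and $\theta$ have zero mean, and $\omega$ is defined on $\overline\Omega$ and has bounded support.
\end{defn}

To a state we attach the following quantities. First,
\[
\psi=(1+G(\eta))^{-1}\theta,\qquad\nu=G(\eta)\psi,\qquad f=\psi_x-i\nu,\qquad\BB=\tfrac12\RE(f^2/\zeta_x).
\]
Next, $\phi$ is the harmonic extension of $\psi$, the field $w$ is given by \eqref{eq:Psi}, and
\[
v=w+\nabla\phi,\qquad X=w+2\nabla\phi,\qquad W=\ul{w_1}.
\]
The rotational pressure $Q$, with $\nabla Q\in L^2$, is defined by
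\begin{equation}\label{eq:Qweak}
\int_\Omega(\nabla Q+w\cdot\nabla X)\cdot\nabla\varphi=0\quad\text{whenever }\nabla\varphi\in L^2(\Omega).
\end{equation}
We normalize it so that $q=\ul Q$ has zero mean. Since $w\cdot\nabla$ acts as $W\partial_x$ on traces and $N\cdot\ul X=2\nu$, this problem reads
\begin{equation}\label{eq:Q}
\Delta Q=-\tr(\nabla w\nabla X),\qquad N\cdot\ul{\nabla Q}=-W\big(2\nu_x+\ul{X_1}\,\eta_{xx}\big),\qquad\partial_yQ|_\Gamma=0.
\end{equation}
The straightened transport field is
\[
b=\Big(\wt v_1,\ \frac{\wt v_2-\kappa\eta_x\wt v_1-\kappa\nu}{1+\kappa'\eta}\Big).
\]
It is tangent to $\partial S$ for every state. Finally, we put $\mu=(|D|/(1+|D|))^{1/2}$ and
\[
u=D^2\eta+i\mu\theta,\qquad\Lambda=D^2-\tfrac12|D| .
\]
By the Marcinkiewicz multiplier theorem, the norms of $u$ and of $(\eta_{xx},\theta)$ in $W^{k,p}$ are equivalent for $1<p<\infty$. The multiplier $\mu D^2-\Lambda$ has a bounded symbol.

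\begin{prop}\label{prop:red}
For smooth solutions, the system \eqref{eq:Euler}--\eqref{eq:beam} is equivalent to
\begin{equation}\label{eq:red}
\partial_tu+i\Lambda u=\NN,\qquad\partial_t\wt\omega+b\cdot\nabla\wt\omega=0,
\end{equation}
where
\begin{equation}\label{eq:N}
\NN=D^2(1+|D|)^{-1}R\psi+i\mu\big(\sigma\eta_{xx}-g\eta-\BB+q\big)-i(\mu D^2-\Lambda)u .
\end{equation}
\end{prop}
\begin{proof}
Suppose first that \eqref{eq:Euler} holds and that $\partial_t\eta=\nu$. Put $D_t=\partial_t+v\cdot\nabla$ and $Q^*=p+gy+\partial_t\phi+\frac12|\nabla\phi|^2$. Then $D_tw+w\cdot\nabla\nabla\phi+\nabla Q^*=0$, that is,
\[
\nabla Q^*+w\cdot\nabla X=-(D_tw-w\cdot\nabla v).
\]
The right-hand side is divergence free and tangent to $\Gamma$. It is also tangent to $\Sigma$. Indeed, differentiating $N\cdot\ul w=0$ along the flow and $N\cdot\ul v=\nu$ in $x$, we get
\[
N\cdot\ul{D_tw}=W(\nu_x+\ul{v_1}\,\eta_{xx})=N\cdot\ul{w\cdot\nabla v}.
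\]
Thus $Q^*=Q$ up to a function of time. We have $\partial_t\psi=\ul{\partial_t\phi}+\nu\,\ul{\partial_y\phi}$ and $\frac12|\ul{\nabla\phi}|^2-\nu\,\ul{\partial_y\phi}=\BB$. It follows that $\partial_t\psi=q-\ul p-g\eta-\BB$, up to a function of time. So, up to such a function, the beam equation is equivalent to
\begin{equation}\label{eq:theta}
\partial_t\theta+D^4\eta=\sigma\eta_{xx}-g\eta-\BB+q .
\end{equation}

For any state, the definition of $\psi$ can be written
\begin{equation}\label{eq:psi}
\psi=(1+|D|)^{-1}(\theta-R\psi),\qquad\nu=\theta-\psi=\mu^2\theta+(1+|D|)^{-1}R\psi .
\end{equation}
Since $\mu$ annihilates constants, the equation $\partial_t\eta=\nu$ and \eqref{eq:theta} are the real and imaginary parts of the first equation in \eqref{eq:red}. The second equation is $D_t\omega=0$.

Conversely, \eqref{eq:red} gives $\partial_t\eta=\nu$ and $D_t\omega=0$, so $D_tv$ is curl free. Its circulation around the cylinder vanishes: this holds because $\gamma$ is constant if $h<\infty$, and because $D_tv\in L^2$ if $h=\infty$. Hence $D_tv=-\nabla(p+gy)$ for some $p$. The computation above then gives the beam equation, for the right choice of the additive constant in $p$.
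\end{proof}

\section{Estimates of the original unknowns and of the source term}\label{sec:source}

We consider a fixed state and use three kinds of constants. Each is bounded by a nondecreasing function of the quantities listed:
\begin{itemize}
\item $K_0$: $\ 1/d$, $\ \nm u_{L^2}$, $\ \nm w_{L^2}$ and $\ \nm\omega_{L^2\cap L^\infty}$;
\item $K_1$: the same quantities and $\nm u_{H^1}$;
\item $K_2$: the same quantities, $\nm u_{H^{7/4}}$ and $\nm{\nabla\omega}_{L^\infty}$.
\end{itemize}
For an integer $m\geq3$, we set
\[
Z_m=\nm u_{H^{m-1/2}(\T)}+\nm{\wt\omega}_{H^{m-1}(S)} .
\]
We first recover $\psi$ and $\nu$ from $u$.

\begin{prop}\label{prop:back}
We have $\nm f_{L^2}\leq K_0$ and
\[
\nm f_{W^{1,4}}\leq K_0\big(1+\nm u_{W^{1,4}}\big),\qquad\nm f_{H^s}\leq K_1\big(1+\nm u_{H^s}\big)\quad(s\geq1).
\]
\end{prop}
\begin{proof}
Since $G\geq0$, we have $\nm\nu_{L^2}\leq\nm\theta_{L^2}$. Lemma~\ref{lem:Rellich} then bounds $f$ and $R\psi$ in $L^2$ by $K_0$. By \eqref{eq:psi}, $\nm f\leq C(\nm\theta+\nm{R\psi})$ in each of the norms $W^{1,4}$ and $H^s$. For every $\eps>0$,
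\[
\nm{R\psi}_{W^{1,4}}\leq\eps\nm{R\psi}_{W^{2,4/3}}+C_\eps K_0,\qquad\nm{R\psi}_{H^s}\leq\eps\nm{R\psi}_{H^{s+1}}+C_\eps K_0 .
\]
The first inequality and \eqref{eq:Rlow}, with $\eps$ small, give the bound in $W^{1,4}$. Next, \eqref{eq:Rmid} gives $\nm f_{H^1}\leq K_1$. The second inequality and \eqref{eq:Rhigh} then give the bound in $H^s$.
\end{proof}

Together with Proposition~\ref{prop:R} and the tame product rule, this shows that the part $\NN_0=\NN-i\mu q$ of the source term satisfies
\begin{equation}\label{eq:N0}
\nm{\NN_0}_{W^{1,4/3}}\leq K_0\big(1+\nm u_{W^{1,4}}\big),\qquad\nm{\NN_0}_{H^s}\leq K_1\big(1+\nm u_{H^s}\big)\quad(s\geq1).
\end{equation}
It remains to estimate $q$. Let $Q_0$ be the solution of \eqref{eq:Qweak} in which both the unknown and the test functions are required to vanish on $\Sigma$. Then $\Delta Q_0=\Delta Q$, $\partial_yQ_0|_\Gamma=0$ and $\nm{\nabla Q_0}_{L^2}\leq\nm{w\cdot\nabla X}_{L^2}$. The function $Q-Q_0$ is the harmonic extension of $q$, so
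\begin{equation}\label{eq:Gq}
Gq=-W\big(2\nu_x+\ul{X_1}\,\eta_{xx}\big)-N\cdot\ul{\nabla Q_0}.
\end{equation}

\begin{prop}\label{prop:source}
The following estimates hold:
\begin{align}
\nm\NN_{W^{1,4/3}}&\leq K_0\big(1+\nm u_{W^{1,4}}\big),\label{eq:N1}\\
\nm\NN_{H^{7/4}}&\leq K_1\big(1+\nm u_{H^{7/4}}\big),\label{eq:N2}\\
\nm{\nabla v}_{L^\infty}&\leq K_1\big(\nm u_{H^{7/4}}+\log(2+\nm{\nabla\omega}_{L^\infty})\big).\label{eq:Lip}
\end{align}
Moreover, for $m\geq3$,
\begin{equation}\label{eq:N3}
\nm b_{W^{1,\infty}}\leq K_2,\qquad\nm\NN_{H^{m-1/2}}+\nm b_{H^{m-1}}\leq K_2(1+Z_m).
\end{equation}
\end{prop}
\begin{proof}
\emph{Proof of \eqref{eq:N1}.} Put $Y=1+\nm u_{W^{1,4}}$. By Proposition~\ref{prop:back}, $\nm\psi_{H^2}+\nm\nu_{H^1}\leq K_0Y$. Applying \eqref{eq:W24} with $p=4$ to $\Psi$ and $\phi$, we get
\[
\nm w_{W^{1,4}}\leq K_0,\qquad\nm X_{W^{1,4}}\leq K_0Y .
\]
Hence $w\cdot\nabla X$ and $\tr(\nabla w\nabla X)$ are bounded in $L^2$ by $K_0Y$. Estimate \eqref{eq:W24} with $p=2$ gives $\nm{\nabla Q_0}_{H^1}\leq K_0Y$. Since $W^{1,4}(\Omega)\subset L^\infty$, formula \eqref{eq:Gq} gives $\nm{Gq}_{L^2}\leq K_0Y$. By Lemma~\ref{lem:Rellich}, $\nm q_{H^1}\leq K_0Y$. With \eqref{eq:N0}, this proves \eqref{eq:N1}.

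\emph{Proof of \eqref{eq:N2} and \eqref{eq:Lip}.} Now put $Y=1+\nm u_{H^{7/4}}$. By Proposition~\ref{prop:back}, $\psi$ is bounded by $K_1Y$ in $H^{11/4}\subset C^{2,1/4}$. Thus \eqref{eq:Schauder} and \eqref{eq:W2p} give
\begin{equation}\label{eq:phiw}
\nm{\nabla\phi}_{C^{1,1/4}}\leq K_1Y,\qquad\nm w_{W^{1,8}\cap W^{1,16}}\leq K_1 .
\end{equation}
The first bound, together with \eqref{eq:log} applied to $\Psi$, proves \eqref{eq:Lip}.

By \eqref{eq:phiw}, $\tr(\nabla w\nabla X)$ is bounded in $L^8$, and $w\cdot\nabla X$ in $L^2$, by $K_1Y$. So $\nm{\nabla Q_0}_{W^{1,8}}\leq K_1Y$ by \eqref{eq:W2p}. Functions of $W^{1,8}(\Omega)$ have traces in $W^{7/8,8}(\T)\subset H^{3/4}(\T)$, and $H^{3/4}(\T)$ is an algebra. The functions $W$, $\eta_x$, $\eta_{xx}$ and $\ul{X_1}=W+2\RE(f/\zeta_x)$ are bounded in this algebra by $K_1$. The functions $\nu_x$ and $\ul{\nabla Q_0}$ are bounded in it by $K_1Y$. By \eqref{eq:Gq} and \eqref{eq:Rmid},
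\begin{equation}\label{eq:q74}
\nm{Gq}_{H^{3/4}}+\nm q_{H^{7/4}}\leq K_1Y .
\end{equation}
With \eqref{eq:N0}, this proves \eqref{eq:N2}.

\emph{Proof of \eqref{eq:N3}.} By \eqref{eq:Schauder}, $w$ and $\nabla\phi$ are bounded in $C^{1,1/4}$ by $K_2$. The functions $\nu_x$ and $\eta_{xx}$ are bounded in $L^\infty$ by $K_2$. This gives the first estimate.

We also have $\nm{\nabla Q}_{L^2\cap L^\infty}\leq K_2$. Indeed, $\nabla Q_0$ is bounded in $W^{1,8}$. Moreover $|\nabla(Q-Q_0)|$ is the modulus of an element of $\mathcal A$. By the maximum principle it is bounded by its supremum on $\Sigma$, hence by $\nm{q_x}_{L^\infty}+\nm{Gq}_{L^\infty}$, and \eqref{eq:q74} applies.

Lemma~\ref{lem:divcurl} with $k=m$ and Proposition~\ref{prop:back} give
\[
\nm{\wt w}_{H^m}+\Vert\wt{\nabla\phi}\Vert_{H^m}\leq K_2(1+Z_m).
\]
The bound on $b$ follows from the tame product rule. All the factors in the right-hand sides of \eqref{eq:Q} are bounded in $L^\infty$ by $K_2$. The same rule therefore bounds $\wt{\Delta Q}$ in $H^{m-2}$ and $N\cdot\ul{\nabla Q}$ in $H^{m-3/2}$ by $K_2(1+Z_m)$. Lemma~\ref{lem:divcurl} with $k=m-1$ gives the same bound for $\wt{\nabla Q}$ in $H^{m-1}$, and so for $q_x=\ul{\partial_xQ}+\eta_x\ul{\partial_yQ}$ in $H^{m-3/2}$. We conclude with \eqref{eq:N0}.
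\end{proof}

For the local theory we also need to compare two states. We call a set of states \emph{bounded} if $Z_4$ and $1/d$ are bounded on it and the supports of $\wt\omega$ lie in a fixed bounded set. By \eqref{eq:Psi} and the Sobolev embeddings, $K_2$ is bounded on such a set.

\begin{prop}\label{prop:diff}
Denote by $[\,\cdot\,]$ the difference between the values of a quantity at two states. On any bounded set of states, there is a constant $K$ such that
\[
\nm{[\NN]}_{H^{1/2}}+\nm{[b]}_{L^2}\leq K\big(\nm{[u]}_{H^{1/2}}+\nm{[\wt\omega]}_{L^2}\big).
\]
\end{prop}
\begin{proof}
Let $\Xi$ be the quantity in parentheses. We use the shape derivative formula \cite[Theorem 3.21]{Lannes},
\[
\mathrm d_\eta G(\eta)\psi\cdot\dot\eta=-G(\eta)\big(\ul{\partial_y\phi}\,\dot\eta\big)-\partial_x\big(\ul{\partial_x\phi}\,\dot\eta\big).
\]
We integrate it along the segment from $\eta_2$ to $\eta_1$, with $\psi=\psi_2$. On this segment, Proposition~\ref{prop:R} shows that $\ul{\nabla\phi}$ is bounded in $H^{5/2}$ and that $G$ is bounded from $H^{5/2}$ to $H^{3/2}$. Hence $\nm{[G]\psi_2}_{H^{3/2}}\leq K\Xi$.

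We have $(1+G(\eta_1))[\psi]=[\theta]-[G]\psi_2$. By Lemma~\ref{lem:Rellich}, \eqref{eq:psi} and \eqref{eq:Rmid}, this gives $\nm{[\psi]}_{H^{3/2}}+\nm{[\nu]}_{H^{1/2}}\leq K\Xi$. Since $[R\psi]=R(\eta_1)[\psi]+[G]\psi_2$, we obtain $\nm{[\NN_0]}_{H^{1/2}}\leq K\Xi$.

Next we subtract the straightened elliptic problems that define $\Psi$ and $\phi$. Their coefficients differ by at most $K\Xi$ in $H^1(S)$, and the gradients of their solutions are bounded in $W^{1,\infty}$. The variational estimate and $H^2$ regularity give
\[
\nm{[\wt w]}_{H^1}+\Vert[\wt{\nabla\phi}]\Vert_{H^1}\leq K\Xi .
\]
This bounds $[b]$ and $[\wt{w\cdot\nabla X}]$ in $L^2$. Finally we subtract the straightened forms of \eqref{eq:Qweak}. As $\nabla Q$ is bounded in $L^\infty$, we get $\Vert\nabla[\wt Q]\Vert_{L^2}\leq K\Xi$, and therefore $\nm{[q]}_{H^{1/2}}\leq K\Xi$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

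In this section, $(\eta,v)$ is a smooth solution on $[0,T)$ with admissible data, and $h+\eta\geq d_0>0$. The energy bounds $\nm{\eta}_{H^2}$, $\nm\nu_{L^2}$ and $\nm w_{L^2}$. By Lemma~\ref{lem:Rellich} it also bounds $\nm\psi_{H^1}$, hence $\nm u_{L^2}$. The norms of $\omega$ in $L^2$ and $L^\infty$ are constant. Therefore $K_0$ is bounded on $[0,T)$ by a constant $\mathcal K$ of the type described in Theorem~\ref{thm:bound}.

\begin{prop}\label{prop:H1}
For $0\leq t<T$, we have $1+\nm{u(t)}_{H^1}\leq\mathcal Ke^{\mathcal Kt}(1+\nm{u(0)}_{H^1})$.
\end{prop}
\begin{proof}
Let $I=[t_0,t_0+\tau]\subset[0,T)$ with $\tau\leq1$. The quantity
\[
M=\nm u_{L^\infty(I;H^1)}+\nm u_{L^4(I;W^{1,4})}
\]
is finite because the solution is smooth. We apply Lemma~\ref{lem:Str} to $u$ and $u_x$, and then use \eqref{eq:N1} and H\"older's inequality in time:
\[
M\leq C\nm{u(t_0)}_{H^1}+C\nm\NN_{L^{4/3}(I;W^{1,4/3})}\leq C\nm{u(t_0)}_{H^1}+C\mathcal K\tau^{1/2}(1+M).
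\]
If $C\mathcal K\tau^{1/2}\leq1/2$, then $M\leq2C\nm{u(t_0)}_{H^1}+1$. This condition on $\tau$ does not depend on $t_0$, so we can iterate.
\end{proof}

\begin{prop}\label{prop:high}
If $T<\infty$, then $\nm v_{L^\infty}$ and all the $Z_m$ are bounded on $[0,T)$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:H1}, $K_1$ is bounded on $[0,T)$. Since $\Lambda$ is self-adjoint, \eqref{eq:N2} gives
\[
\frac{\mathrm d}{\mathrm dt}\nm u_{H^{7/4}}\leq K_1\big(1+\nm u_{H^{7/4}}\big),
\]
so $\nm u_{H^{7/4}}$ is bounded.

Along trajectories, $D_t|\nabla\omega|\leq|\nabla v||\nabla\omega|$. By \eqref{eq:Lip}, the function $\ell(t)=\log(2+\nm{\nabla\omega(t)}_{L^\infty})$ then satisfies
\[
\ell(t)\leq\ell(0)+\int_0^t\nm{\nabla v}_{L^\infty}\dd t'\leq\ell(0)+C\int_0^t(1+\ell)\dd t',
\]
with $C$ independent of $t<T$. By Gr\"onwall's lemma, $\ell$ is bounded. Hence $K_2$ is bounded, and so is $\nm v_{L^\infty}$.

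Since $b$ is tangent to $\partial S$, the usual commutator estimate gives
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm dt}\nm{\wt\omega}_{H^{m-1}}\leq C\big(\nm{\nabla b}_{L^\infty}\nm{\wt\omega}_{H^{m-1}}+\nm b_{H^{m-1}}\nm{\nabla\wt\omega}_{L^\infty}\big).
\end{equation}
With \eqref{eq:N3} we obtain $\frac{\mathrm d}{\mathrm dt}Z_m\leq K_2(1+Z_m)$, and we conclude by Gr\"onwall's lemma.
\end{proof}

\section{Proof of the main results}\label{sec:Proof}\label{sec:proof}

We first construct local solutions.

\begin{prop}\label{prop:local}
For admissible data, the system \eqref{eq:Euler}--\eqref{eq:beam} has a unique smooth solution on some interval $[0,T_0]$. For fixed $E$ and $\gamma$, the time $T_0$ can be chosen uniformly on bounded sets of initial states.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:red}, it suffices to solve \eqref{eq:red}. Let $(u^0,\wt\omega^0)$ be constant in time and equal to the data. We define iterates, all with these same data, by
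\[
\partial_tu^{n+1}+i\Lambda u^{n+1}=\NN(u^n,\wt\omega^n),\qquad\partial_t\wt\omega^{n+1}+b(u^n,\wt\omega^n)\cdot\nabla\wt\omega^{n+1}=0 .
\]
No boundary condition is needed, because $b$ is tangent to $\partial S$.

Consider the set of states defined by the following conditions: $Z_4\leq Z_4(0)+1$; the surface is within $d(0)/2$ of $\eta_0$ in $L^\infty$; and the support of $\wt\omega$ is within distance $1$ of its initial position. This set is bounded. Suppose the $n$-th iterate lies in it on $[0,T_0]$. By \eqref{eq:N3} and \eqref{eq:transport}, the growth rate of $Z_4^{n+1}$ is at most $K(1+Z_4^{n+1})$. The support of $\wt\omega^{n+1}$ moves at speed at most $K$, and $\nm{\partial_tu^{n+1}}_{L^2}\leq K(1+Z_4^{n+1})$. Here $K$ does not depend on $n$. So, for $T_0$ small, all the iterates lie in this set.

The same estimates give, for every $m$,
\[
Z_m^{n+1}(t)\leq Z_m(0)+K_m\int_0^t\big(1+Z_m^n+Z_m^{n+1}\big)\dd t'.
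\]
Hence each $Z_m^n$ is bounded on $[0,T_0]$, uniformly in $n$.

Let $\Xi^n=\nm{u^{n+1}-u^n}_{H^{1/2}}+\nm{\wt\omega^{n+1}-\wt\omega^n}_{L^2}$. Proposition~\ref{prop:diff} and the $L^2$ estimate for transport equations give $\Xi^n(t)\leq K\int_0^t(\Xi^n+\Xi^{n-1})\dd t'$. Thus the iterates converge in this norm, uniformly on $[0,T_0]$. By interpolation they converge in every Sobolev norm, and the limit solves \eqref{eq:red}. It is smooth in time, as one sees by differentiating the equations and the straightened elliptic problems. The same difference estimate proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
We have $\theta=\eta_t+\psi$ and $\nm\psi_{H^1}\leq\mathcal K$. Therefore $\nm u_{H^1}$ and $\nm\eta_{H^3}+\nm{\eta_t}_{H^1}$ are equivalent up to an additive constant $\mathcal K$. The theorem follows from Proposition~\ref{prop:H1}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:infinite} and~\ref{thm:finite}]
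Let $[0,T)$ be the maximal interval of existence. Suppose that $T<\infty$ and that $h+\eta$ is bounded below by a positive constant on $[0,T)\times\T$. By Proposition~\ref{prop:high}, $Z_4$ and $\nm v_{L^\infty}$ are bounded, so the support of the vorticity stays in a bounded set. The states at times $t<T$ thus form a bounded set. Proposition~\ref{prop:local}, applied at a time close to $T$, extends the solution beyond $T$. This is a contradiction.

When $h=\infty$, the lower bound is automatic, so $T=+\infty$. The symmetry $(t,v)\mapsto(-t,-v)$ gives the solution for negative times. This proves Theorem~\ref{thm:infinite}.

When $h<\infty$ and $T<\infty$, we have shown that $\inf(h+\eta)=0$ on $[0,T)\times\T$. The energy bounds $\eta$ in $H^2$ and $\partial_t\eta$ in $L^2$, so $\eta(t)$ converges uniformly as $t\to T$. Hence $\min_x(h+\eta(t,x))$ tends to $0$. By \eqref{eq:sup}, this is impossible if $E<45h^2/\pi^3$.
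\end{proof}

\appendix
\section{Harmonic analysis on the circle}\label{ap}

\subsection{Commutators}

The following estimates are of the type introduced by Calder\'on~\cite{Calderon}. We include the short proof.

\begin{lem}\label{lem:comm}
Let $A=P$ or $A=\HH$, and let $j\in\{0,1\}$. For smooth functions $a$ and $f$,
\[
\nm{\partial_x[a,A]\partial_x^jf}_{L^{4/3}}\leq C\nm a_{H^{j+1}}\nm f_{L^4},\qquad\nm{\partial_x[a,A]\partial_x^jf}_{L^2}\leq C\nm a_{H^{j+2}}\nm f_{L^2}.
\]
\end{lem}
\begin{proof}
The operator $1+i\HH-2P$ is the mean value, for which the estimates are clear. So we may take $A=P$. Write $f_+=Pf$ and $f_-=f-f_+$, and do the same for a test function $\varphi$. These projections are bounded on $L^2$ and $L^4$, and
\[
\int_\T\varphi\,\partial_x[a,P]\partial_x^jf\dd x=\int_\T a\,\big(\partial_x^jf_-\,\partial_x\varphi_--\partial_x^jf_+\,\partial_x\varphi_+\big)\dd x .
\]
In each product the two frequencies $k,k'$ have the same sign, so $|k|,|k'|\leq|k+k'|$. Young's inequality for Fourier coefficients gives the second estimate.

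For the first, let $\Delta_l$ and $S_l$ be the Littlewood--Paley blocks and partial sums. By the same observation, $\Delta_l(\partial_x^jf_\pm\,\partial_x\varphi_\pm)$ is unchanged when $S_{l+3}$ is applied to both factors. With $Mf_\pm$ the maximal function of $f_\pm$, we get
\[
\nm{\partial_x^jf_\pm\,\partial_x\varphi_\pm}_{H^{-j-1}}^2\leq C\int_\T(Mf_\pm)^2\sum_l\big|2^{-l}S_{l+3}\partial_x\varphi_\pm\big|^2\dd x\leq C\nm f_{L^4}^2\nm\varphi_{L^4}^2,
\]
by the maximal and square function inequalities in $L^4$.
\end{proof}

\subsection{The Strichartz inequality}

\begin{lem}\label{lem:Str}
Let $I=[t_0,t_0+\tau]$ with $\tau\leq1$. Every smooth solution of $\partial_tu+i\Lambda u=F$ on $I\times\T$ satisfies
\[
\nm u_{L^\infty(I;L^2)}+\nm u_{L^4(I\times\T)}\leq C\big(\nm{u(t_0)}_{L^2}+\nm F_{L^{4/3}(I\times\T)}\big),
\]
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
Zygmund's inequality \cite{Zygmund,Bourgain} states that $\Vert e^{-itD^2}u_0\Vert_{L^4(\T\times\T)}\leq C\nm{u_0}_{L^2}$. On positive frequencies, and also on nonpositive ones, $e^{-it\Lambda}$ is $e^{-itD^2}$ followed by a translation in $x$. Hence $\Vert e^{-it\Lambda}u_0\Vert_{L^4(I\times\T)}\leq C\nm{u_0}_{L^2}$.

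By duality, $\Vert\int_Je^{it'\Lambda}F(t')\dd t'\Vert_{L^2}\leq C\nm F_{L^{4/3}(I\times\T)}$ for every interval $J\subset I$. This gives the bound in $L^\infty(I;L^2)$. It also shows that $F\mapsto\int_Ie^{-i(t-t')\Lambda}F(t')\dd t'$ maps $L^{4/3}(I\times\T)$ to $L^4(I\times\T)$. Since $4/3<4$, the Christ--Kiselev lemma~\cite{CK} gives the same bound for the integral restricted to $t'<t$, which is Duhamel's term.
\end{proof}

\end{document}
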